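\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\sch}{\mathsf{ch}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bd}{\mathbf{d}}
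\newcommand{\be}{\mathbf{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{GW/PT correspondence for toric threefolds with terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the descendent Gromov--Witten/stable pairs correspondence for all projective $\bQ$-factorial toric 3-folds with terminal singularities, viewed as orbifolds. These singularities are not Gorenstein and have no crepant resolution. At a point of index $r$, a stable pair carries an $r$-core. Fixing the core corresponds to inserting its Schur function, evaluated on the twisted descendents. More generally, the local insertions of the two theories are matched by the isomorphism between the homogeneous and the principal realizations of the basic representation of $\widehat{\mathfrak{sl}}_r$. The proof rests on a characterization of local Gromov--Witten insertions by the poles of their vertices.
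\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The conjectures of \cite{MNOP} relate two ways of counting curves on a smooth projective 3-fold, by stable maps and by sheaves. We use the version with stable pairs \cite{PT1}. It was proved for toric 3-folds in \cite{MOOP, MPT}, and extended to descendents by Pandharipande--Pixton \cite{PP3}. For primary insertions it is now known for 3-folds with nef anticanonical class \cite{Par} and for logarithmic toric pairs \cite{MR}.

For orbifolds, the correspondence has been studied along transverse du Val singularities. There the twisted sectors have age one, and their variables are matched with the variables counting colored points. The toric Calabi--Yau case of type $A$ was settled in \cite{BCY, RZ, Ross}; see \cite{BM} for degree zero in type $D$. Zhou and Zong \cite{ZZ} went beyond the Calabi--Yau condition. They treated $[\bC^2/\bZ_r]\times\bP^1$ by comparing it with its crepant resolution.

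The singularities that cannot be avoided in dimension three are of another kind: the minimal model program produces \emph{terminal} singularities. A terminal quotient singularity is what appears if, in the geometry of \cite{ZZ}, the group is allowed to rotate $\bP^1$ as well. The picture then changes. There is no crepant resolution, and no sector has age one. On the sheaf side, the virtual dimension depends quadratically on the numbers of colored points. To our knowledge, no correspondence has been formulated in this setting. In this paper we find one, and prove it for toric 3-folds.

\subsection{Summary of results} \label{summary}

Let $\cX$ be the orbifold associated with a projective $\bQ$-factorial toric 3-fold with terminal singularities. By \cite{MS}, the chart at each stacky point $o$ has the form
\begin{equation} \label{chart}
\cU=[\bC^3/\bZ_r], \qquad \zeta\cdot(x_1,x_2,x_3)=(\zeta^a x_1,\zeta^{-a}x_2,\zeta x_3),
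\end{equation}
where $\bZ_r$ is the group of $r$-th roots of unity, $0<a<r$, and $\gcd(a,r)=1$. Put $\delta=a/r$. These numbers depend on $o$. For a curve class $\beta$, let $d_\beta=\int_\beta c_1(\cX)\in\bQ$, and define
$$
Z_\GW(\cX;\Xi)_\beta=\sum_g(-1)^{g-1}v^{2g-2+d_\beta}\langle\Xi\rangle'_{g,\beta},\qquad
Z_\PT(\cX;\Xi)_\beta=\sum_{[F]}(-1)^{\chi(F)}Q^{\ch_3(F)}\int_{[P(\cX,[F])]^\vir}\Xi .
$$
The prime indicates possibly disconnected domains with no contracted connected component. The second sum is over numerical classes $[F]$ with support $\beta$. For smooth $\cX$, with $v=-iu$ and $Q=-q$, these are the usual normalized series.

Both theories have descendents $\tau_k(\gamma)$, $\gamma\in H^*(\cX,\bQ)$. Each also has \emph{local insertions} at $o$. In GW theory they are the descendents $\tau_j(\one_k)$ of the twisted sectors, $0<k<r$. In PT theory they are the monomials
\begin{equation} \label{PT-local}
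\cA=[\lambda]\ \sch_{j_1}(\zeta_1)\cdots\sch_{j_s}(\zeta_s),\qquad j_i\geq1,\quad 1\neq\zeta_i\in\bZ_r .
\end{equation}
Here $\lambda$ is an $r$-core, and $[\lambda]$ fixes the class of $F|_o$ as a representation of $\bZ_r$. The $\sch_j(\zeta)$ are twisted Chern characters of the universal complex at $o$. See Section \ref{cores} for the definitions.

Let $\Lambda=\bC[p_1,p_2,\dots]$ be the ring of symmetric functions, and $\Lambda'=\bC[p_N: r\nmid N]$. The Schur function $s_\lambda$ of an $r$-core lies in $\Lambda'$. Consider the vertex operator
$$
\Gamma(X;w)=\exp\Big(\sum_{k>0}\frac{X^k-1}{k}p_kw^k\Big)\exp\Big(\sum_{k>0}(1-X^{-k})w^{-k}\frac{\partial}{\partial p_k}\Big),
$$
which acts on $\Lambda'$ when $X\in\bZ_r$. For a partition $\nu$ with hook lengths $h$ and contents $c$, let
$$
\sigma(\nu)=\prod_{\square\in\nu}(-1)^{1+\lfloor h(\square)\delta\rfloor+\lfloor-c(\square)\delta\rfloor}.
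$$
Writing $[w^m]$ for the coefficient of $w^m$, define
$$
\Theta(\cA)=\sigma(\lambda)\prod_{i=1}^s\Big(\frac{(-1)^{(a+1)j_i}}{j_i!}\,[w^{rj_i}]\,\Gamma(\zeta_i;w)\Big)\,s_\lambda\ \in\Lambda' .
$$
We regard $\Theta(\cA)$ as a GW insertion by the substitution
\begin{equation} \label{subst}
p_N=(-1)^{\lceil N\delta\rceil}\,v^{1-N/r}\,\so_N,\qquad \so_N:=r\,(k/r)_{j+1}\,\tau_j(\one_k),\qquad N=rj+k,\quad 0<k<r,
\end{equation}
where $(c)_m=c(c+1)\cdots(c+m-1)$. Finally, let $\Xi\mapsto\overline\Xi$ be the descendent correspondence of \cite{PP3}, recalled in Section \ref{smooth}.

\begin{theorem}[GW/PT correspondence] \label{main}
Let $\beta\neq0$, let $\cA_o$ be a local PT insertion at each stacky point $o$, and let $\Xi=\tau_{k_1}(\gamma_1)\cdots\tau_{k_l}(\gamma_l)$ with all $\gamma_i$ of positive degree. Then $Z_\PT(\cX;\Xi\prod_o\cA_o)_\beta$ is a rational function of a root of $Q$. Under the change of variables $Q=e^{-v}$,
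$$
Z_\PT\Big(\cX;\ \Xi\prod_o\cA_o\Big)_\beta=Z_\GW\Big(\cX;\ \overline\Xi\prod_o\Theta(\cA_o)\Big)_\beta .
$$
\end{theorem}

The map $\Theta$ is bijective (Lemma \ref{iso}), so the two theories, with these insertions, determine each other. Up to normalization, $\Theta$ is the isomorphism from the homogeneous realization \cite{FK} of the basic representation of $\widehat{\mathfrak{sl}}_r$ to the principal one \cite{KKLW}; compare \cite{LL}.

\begin{corollary} \label{cor}
Let $\Xi$ be a product of primary insertions of positive degree.
\begin{enumerate}[1)]
\item $Z_\PT(\cX;\Xi\prod_o[\lambda_o])_\beta=Z_\GW(\cX;\Xi\prod_o\sigma(\lambda_o)s_{\lambda_o})_\beta$. For empty cores, this is the correspondence of \cite{MNOP} in its usual form.
\item Up to sign, transposing all the $\lambda_o$ has the effect $Q\mapsto Q^{-1}$.
\item The GW series with $\Xi$ and any monomial in the insertions \eqref{subst} is rational in a root of $e^{-v}$.
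\end{enumerate}
\end{corollary}

The main step of the proof is a statement about GW theory alone. A \emph{vertex} is a tensor with three partition indices, which can be placed at $o$ in the localization formula. It is \emph{admissible} if its poles cancel in every projective toric compactification of $\cU$, as those of a geometric vertex do (Definition \ref{adm}).

\begin{theorem}[Theorem \ref{structure}]
Every homogeneous admissible vertex is the GW vertex of a unique polynomial in the twisted descendents, the point descendents and the equivariant parameters.
\end{theorem}

We apply this to the PT vertex, and then identify the polynomial by a one-leg computation.

Several ideas are taken from earlier work. Capped localization is from \cite{MOOP}, and the strategy of fixing a descendent correspondence on one leg is from \cite{PP3}. Those papers pass to three legs using the $A_n$ surfaces; we use residues instead, in the spirit of Givental's recursion. The use of Mumford's relation on the orbifold follows \cite{BGP, ZZ}. The operator computations follow the method of \cite{OP1, JPT, Joh, OOP}.

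The paper is organized as follows. Section 2 contains the definitions and three lemmas on symmetric functions. Section 3 sets up capped localization. Section 4 computes the one-leg GW theory, and Section 5 classifies admissible vertices. Theorem \ref{main} is proved in Section 6.

\section{Geometry}

\subsection{Stable maps}

We use orbifold GW theory as in \cite{AGV}. Marked gerbes are not trivialized, and $\psi$ classes are those of the coarse curve. The sector $\one_k$ corresponds to $e^{2\pi ik/r}$ in \eqref{chart}, and has age $1+k/r$. Relative invariants and the degeneration formula are as in \cite{AF}.

Let $T$ be the dense torus, with tangent weights $t_1,t_2,t_3$ at $o$. We write $\bC[\mathbf t]=\bC[t_1,t_2,t_3]$ and $z=rt_3$. Let $\pt$ be the equivariant point class supported at $o$; its restriction to $o$ is $rt_1t_2t_3$. We grade insertions by
$$
\deg t_i=1,\qquad\deg\tau_j(\one_k)=j+k/r,\qquad\deg\tau_j(\gamma)=j-1+\deg_\bC\gamma .
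$$
The case $r=1$ of a smooth fixed point will be allowed in Section 3 and in Propositions \ref{1D} and \ref{Phi}.

\subsection{Stable pairs and cores} \label{cores}

The moduli spaces of stable pairs $\bI=[\cO_\cX\to F]$ on orbifolds, their virtual classes and their relative versions are constructed in \cite{Lin1, Lin2}. The descendent $\tau_k(\gamma)$ is the pushforward of $\ch_{k+2}(F)\cdot\gamma$ along $\cX$.

Let $\omega$ be the character of $\bZ_r$ given by the function $x_1$. We identify a box of a partition with a monomial $x_1^ix_2^j$, of content $c=i-j$. The derived fiber $F|_o\in\bZ[\omega]/(\omega^r-1)$ has rank zero and trivial determinant. Hence $F|_o=(1-\omega)(1-\omega^{-1})P$, where $P$ is unique modulo $1+\omega+\cdots+\omega^{r-1}$. Such classes $P$ are in bijection with $r$-cores, that is, partitions with no hook length divisible by $r$ \cite{Mac, LL}. So there is a unique $r$-core $\lambda_o$ with
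$$
F|_o=(1-\omega)(1-\omega^{-1})\sum_{\square\in\lambda_o}\omega^{c(\square)} .
$$
The insertion $[\lambda]$ is the characteristic function of the open and closed locus $\lambda_o=\lambda$. Decompose the restriction of the universal complex to $o$ as $\bigoplus_c\bI_c\otimes\omega^c$, and put
$$
\sch_j(\zeta)=\sum_{c\bmod r}\zeta^c\ch_j(\bI_c).
$$

\begin{lemma}
The virtual dimension is $d_\beta-\sum_o|\lambda_o|/r_o$.
\end{lemma}

\begin{proof}
By orbifold Riemann--Roch, the point $o$ contributes
$$
\frac1r\sum_{g\neq1}\frac{1-|\operatorname{tr}(g,\bI|_o)|^2}{|1-\omega(g)|^2(1-g^{-1})}=\frac1r\sum_{g\neq1}\frac{H(g)}{1-g^{-1}}=\frac1{2r}\sum_{g\neq1}H(g)
$$
to $\chi(\cO_\cX,\cO_\cX)-\chi(\bI,\bI)$. Here $H=\sum_{\square\in\lambda_o}(\omega^h+\omega^{-h})$ is the tangent character of the Hilbert scheme of $\bC^2$ at $\lambda_o$. It has no invariant part, and $H(1)=2|\lambda_o|$.
\end{proof}

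Accordingly, \eqref{PT-local} has degree $|\lambda|/r+\sum j_i$. Riemann--Roch also gives
$$
\ch_3(F)=\chi(F)-d_\beta/2-\sum_oc_o,
$$
where $c_o\in\bQ$ depends only on the chart and on $\lambda_o$. In relative geometries we use this formula as the definition of $\ch_3$.

\subsection{Fock space}

Let $\alpha_{-k}=p_k$ and $\alpha_k=k\,\partial/\partial p_k$ for $k>0$. Let $F_2$ be the cut-and-join operator, so that $F_2s_\nu=c(\nu)s_\nu$, where $c(\nu)$ is the sum of the contents. The boson--fermion correspondence identifies the modes of $\Gamma$ with the operators $\mathcal E_m$ of \cite{OP1}. In particular,
\begin{align}
[w^0]\,\Gamma(X;w)\,s_\nu&=\Big(1-(1-X)(1-X^{-1})\sum_{\square\in\nu}X^{c(\square)}\Big)s_\nu, \label{zero-mode}\\
e^{-cF_2}\,\alpha_m\,e^{cF_2}&=\frac{X^{m/2}}{X^{1/2}-X^{-1/2}}\,[w^{-m}]\,\Gamma(X;w),\qquad X=e^{cm}. \label{conj}
\end{align}

\begin{lemma} \label{iso}
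$\Theta$ is an isomorphism from the span of the monomials \eqref{PT-local} to $\Lambda'$.
\end{lemma}

\begin{proof}
Cores and quotients identify $\Lambda$ with $\bigoplus_\lambda\Lambda^{\otimes r}$. Multiplication $\alpha_{-j}^{(c)}$ by $p_j$ in the $c$-th factor moves a bead $j$ steps on the $c$-th runner of the abacus. We have $p_{rj}=\sum_c\alpha^{(c)}_{-j}$, and for $\zeta\neq1$ the operator $[w^{rj}]\Gamma(\zeta;w)$ is a nonzero multiple of $\sum_c\zeta^c\alpha^{(c)}_{-j}$. Thus these operators commute, and $\Lambda$ is free on the $s_\lambda$ over the polynomial ring that they generate. Now set all $p_{rj}=0$.
\end{proof}

Introduce variables $y_1,y_2,\dots$, and put
$$
\xi(w)=w^{-r}+\sum_{j>0}y_jw^{rj},\qquad J(w)=\sum_{r\nmid k}\alpha_kw^{-k}.
$$

\begin{lemma} \label{R}
There is a $\bC[y]$-linear automorphism $R$ of $\Lambda'[y]$, fixing $s_\lambda$ for every $r$-core $\lambda$, such that
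$$
R\ [w^0]\big(w^{-N}\mathsf G\big)\ R^{-1}=[w^0]\big(\xi^{N/r}\mathsf G\big)
$$
for all $N$, whenever $\mathsf G=J(w)$ or $\mathsf G=\Gamma(\zeta;w)$ with $1\neq\zeta\in\bZ_r$.
\end{lemma}

\begin{proof}
For $n>0$ divisible by $r$, let $L_n=\frac12\sum_{r\nmid k}\alpha_k\alpha_{n-k}$. In both cases $[L_n,\mathsf G]=w^n(w\partial_w+n)\mathsf G$. For $\Gamma$, the term $n$ is the double contraction $\frac12\sum_{0<k<n}(\zeta^k-1)(\zeta^{-k}-1)$. Hence $\big[L_n,[w^0](f\mathsf G)\big]=-[w^0](w^{n+1}f'\mathsf G)$. Take $R=\exp(\sum_{j>0}c_jL_{rj})$, with $c_j\in\bC[y]$ determined by $\exp(-\sum c_jw^{rj+1}\partial_w)w=\xi^{-1/r}$.

On $\Lambda'$, the operator $L_n$ agrees with the full Virasoro operator, which acts on Schur functions by removing rim hooks of size $n$. A core has none, so $L_ns_\lambda=0$.
\end{proof}

\begin{lemma} \label{sign}
Summing over the partitions $\nu$ with $r$-core $\lambda$,
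$$
\sum_\nu\frac{\sigma(\nu)\,s_\nu}{\prod_{\square\in\nu,\ r\mid h}(-ht)}=\sigma(\lambda)\exp\Big(\frac{(-1)^ap_r}{rt}\Big)s_\lambda .
$$
\end{lemma}

\begin{proof}
Let $|\nu|=|\lambda|+rm$, and let $b$ be the coefficient of $s_\nu$ in $p_r^ms_\lambda/(r^mm!)$. By the Murnaghan--Nakayama rule and the hook formula for the $r$-quotient, $|b|=1/\prod_{r\mid h}h$. Moreover $s_\nu=b\,p_r^ms_\lambda+\cdots$, where the other terms have fewer than $m$ factors $p_{rj}$.

To find the sign of $b$, specialize $p_k=1/(2i\sin\pi k\theta)$. Then $s_\nu=e^{\pi i\theta c(\nu)}/\prod_\square(2i\sin\pi h\theta)$ by \cite[I.3]{Mac}. As $\theta$ decreases to $\delta$, the phase of this number tends to
$$
\sigma(\nu)\,i^{|\nu|}\exp\Big(-\pi i\sum_\square\{-c\delta\}\Big),
$$
where $\{\cdot\}$ is the fractional part. Each rim hook of size $r$ adds $(r-1)/2$ to the last sum. So the phase of $s_\nu/s_\lambda$ tends to $i^m\sigma(\nu)/\sigma(\lambda)$. On the other hand, only the $p_{rj}$ have poles at $\theta=\delta$, and these are simple. Hence $s_\nu/s_\lambda\sim b\,p_r^m$, and $p_r$ has phase $(-1)^{a+1}i$. Therefore $b$ has sign $(-1)^{(a+1)m}\sigma(\nu)/\sigma(\lambda)$, which is the claim.
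\end{proof}

\section{Capped localization}

Let $\bK$ and $\bL$ be the fields of Puiseux series in $v$ and in $Q$. Let $\bL_0\subset\bL$ consist of the rational functions of roots of $Q$. We embed $\bL_0$ in $\bK$ by $Q=e^{-v}$. Let $\bS$ be $\bC[\mathbf t]$ with all nonzero characters inverted.

\subsection{Vertices and tubes} \label{vertices}

Along a relative divisor $\bC^2$ with weights $s_1,s_2$, boundary conditions are partitions $\mu$ with identity weights. In PT theory they stand for Nakajima classes. We multiply $Z_\GW$ by $v^{\ell(\mu)-|\mu|}$ for each such divisor. In both theories, the gluing factor in the degeneration formula is then $(-s_1s_2)^{\ell(\mu)}\mathfrak z(\mu)$, where $\mathfrak z(\mu)$ is the order of the centralizer of the cycle type $\mu$.

A \emph{tube} is the theory of a sum of line bundles $L_1\oplus L_2$ over $\bP^1$, relative to the fibers over $0$ and $\infty$. In degree $n$, the traces of the powers of the two fiber coordinates give a proper map from the moduli space to
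\begin{equation} \label{base}
\bigoplus_{k=1}^nH^0(L_1^k\oplus L_2^k).
\end{equation}
So the Euler class of \eqref{base} is a common denominator for all the invariants. Since they are homogeneous of fixed degree, the series lie in $\bS\otimes\bK$ and $\bS\otimes\bL$ respectively.

Identify the cocharacter lattice of $T$ with $\bZ^3+\bZ\cdot\frac1r(a,-a,1)$. Then $\cU$ is given by the cone on $e_1,e_2,e_3$, and the $t_i$ are the coordinate functions. Let $C_i$ and $D_i$ denote the closures of the $x_i$-axis and of $\{x_i=0\}$. A \emph{framing} of the $i$-th leg is a lattice vector $n_i$ with $t_i(n_i)=-1/r$. Adding the cone on $n_i$ and the $e_j$, $j\neq i$, gives a sum of two line bundles of degrees $-t_j(n_i)$ over the teardrop $C_i=\bP^1[r]$. Its fiber over $\infty$ is an ordinary $\bC^2$.

Fix framings $n_1,n_2,n_3$ with $t_j(n_i)>1$ for $j\neq i$, which we call \emph{standard}. The orbifold defined by the four cones contains no complete curves other than the $C_i$. Its series relative to the three fibers at infinity are the \emph{capped vertices} $V_\GW(\cdot)$ and $V_\PT(\cdot)$, whose argument is an insertion supported at $o$. The moduli spaces are proper, so for non-localized insertions the entries lie in $\bK[\mathbf t]$ and $\bL[\mathbf t]$.

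Let $\cW$ be a projective toric orbifold with charts of the form \eqref{chart}. For a $T$-invariant effective 1-cycle $\bd$, let $Z(\cW;\cdot)_\bd$ be the contribution of the fixed loci with cycle $\bd$.

\begin{proposition} \label{capped}
In both theories, $Z(\cW;\cdot)_\bd$ is obtained by gluing one capped vertex for each fixed point to one tube for each edge, with the degrees prescribed by $\bd$.
\end{proposition}

\begin{proof}
The argument of \cite[Section 2]{MOOP} applies, since the stacky points lie only at vertices. By ordinary localization \cite{Liu, PT2}, $Z_\bd$ is a contraction of bare vertices $V^\circ$, which depend only on the charts, with diagonal edge matrices $E$. In the same way, a capped vertex is $V^\circ$ contracted with $E\Psi$ on each leg, where $\Psi$ is the invertible rubber matrix of $\bC^2$. A tube has the form $\Psi E\Psi$. Two adjacent rubber matrices cancel, because the trivial tube is the identity. The matrices $E$ are multiplicative when an edge is broken at a non-stacky point, by the normalization sequence. It remains to choose the degrees of each tube so that, with those of the two framings, they add up to the normal degrees of the edge. These degrees are integers, since the fractional parts are determined by the isotropy representations.
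\end{proof}

\subsection{The smooth correspondence} \label{smooth}

Pandharipande and Pixton construct a universal matrix $\widetilde{\mathsf K}$, with entries in $\bC[c_1,c_2,c_3]((v))$, and define
$$
\overline{\tau_{\eta_1-1}(\gamma_1)\cdots\tau_{\eta_l-1}(\gamma_l)}=\sum_P\prod_{S\in P}\sum_{\widehat\eta}\tau_{\widehat\eta}\Big(\widetilde{\mathsf K}_{\eta_S,\widehat\eta}\prod_{i\in S}\gamma_i\Big).
$$
Here $P$ runs over set partitions of $\{1,\dots,l\}$, and the $c_i$ are the Chern classes of the target. The insertion $\tau_{\widehat\eta}(\gamma)$ is $\prod_i\tau_{\widehat\eta_i-1}$ applied to the pushforward of $\gamma$ to the small diagonal. The formula makes sense in the rational cohomology of an orbifold. We use the following results.

\begin{theorem}[{\cite{BP, OP2, MPT, PP1, PP2}, \cite[Theorems 2, 3, 7, 8]{PP3}}] \label{known}
\begin{enumerate}[1)]
\item The PT tubes are rational in a root of $Q$, and equal the GW tubes.
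\item At a smooth fixed point, $V_\PT(\Xi)$ is rational in a root of $Q$, and equals $V_\GW(\overline\Xi)$.
\item The bar operation preserves degrees and fixes products of primary insertions. The displayed expression is $(-v)^{l-|\eta|}\prod\tau_{\eta_i-1}(\gamma_i)$ plus terms with smaller $|\eta|$.
\end{enumerate}
\end{theorem}

Part 2) is proved in \cite{PP3} for trivial framings. The standard framings follow by gluing tubes.

\subsection{Admissible vertices}

Let $\kappa$ be a primitive character of $T$. If $\kappa$ vanishes on the ray of a toric divisor $D\subset\cW$, it is a rational function on $D$. Its divisor $\dv(\kappa|_D)$ is a combination of edges, in which the coefficient of $D\cap D'$ has the sign of $\kappa$ on the ray of $D'$. Each of these cycles has coefficients of both signs, and no edge occurs in two of them. Two invariant cycles are \emph{$\kappa$-equivalent} if their difference is a $\bQ$-linear combination of the $\dv(\kappa|_D)$.

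\begin{lemma} \label{regular}
In both theories, for non-localized insertions, the sum of $Z(\cW;\cdot)_\bd$ over a $\kappa$-equivalence class has no pole along $\kappa=0$.
\end{lemma}

\begin{proof}
Let $T'=\ker\kappa$. In the Stanley--Reisner ring $H^*_T(\cW,\bQ)$, the edges are the nonzero squarefree quadratic monomials. A class $\kappa\sum c_D[D]$ is a combination of edges only if $c_D=0$ whenever $\kappa$ is nonzero on the ray of $D$. So two cycles are $\kappa$-equivalent exactly when they have the same $T'$-equivariant class. That class is locally constant on the $T'$-fixed locus of the moduli space. Our sum is therefore the contribution of an open and closed part of this proper locus. The weights of its virtual normal bundle are not proportional to $\kappa$.
\end{proof}

A \emph{vertex} is any family $V(\mu^1,\mu^2,\mu^3)\in\bS\otimes\bK$ indexed by triples of partitions. It is \emph{homogeneous of degree $e$} if its entries have the degrees that the dimension formula prescribes for $V_\GW$ of an insertion of degree $e$. A \emph{test space} is a projective toric orbifold $\cW\supset\cU$ whose only stacky point is $o$. For insertions $\Xi$ of classes vanishing at $o$, define $Z_\GW(\cW;V,\Xi)_\bd$ by placing $V$ at $o$ in Proposition \ref{capped}.

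\begin{definition} \label{adm}
A vertex $V$ is \emph{admissible} if the following holds for every test space $\cW$, every product $\Xi$ of descendents of classes in $H_T^*(\cW)$ vanishing at $o$, and every $\kappa$: the sum of $Z_\GW(\cW;V,\Xi)_\bd$ over each $\kappa$-equivalence class has no pole along $\kappa=0$.
\end{definition}

Admissible vertices form a $\bK[\mathbf t]$-module. Let
$$
\cG=\bK[\mathbf t]\big[\tau_j(\one_k),\ \tau_j(\pt)\ :\ j\geq0,\ 0<k<r\big].
$$
By Lemma \ref{regular}, $V_\GW(\cO)$ is admissible for every $\cO\in\cG$.

\section{Relative Gromov--Witten theory of $[(\bC^2\times\bP^1)/\bZ_r]$}

\subsection{The teardrop}

We begin with the equivariant theory of the curve $\bP^1[r]$ relative to $\infty$. The coarse curve has tangent weight $z$ at $0$, and $[0]$ is its point class there. For a monomial $\cO$ with $l'$ factors $\tau_j(\one_k)$ and $l''$ factors $\tau_j([0])$, let
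$$
\sH(\cO)=\sum_{g,\mu}\epsilon^{2g-2+\ell(\mu)+l'+2l''}\langle\cO\,|\,\mu\rangle'_g\ p_\mu .
$$
The virtual dimension is $2g-2+\ell(\mu)+|\mu|/r+l''+\sum(1-k/r)$, where the sum is over the twisted markings \cite{JPT}. Hence $\sH(1)=e^{p_r/r\epsilon}$.

Substitute $p_{rj}=y_j/\epsilon$. Call a relative point \emph{twisted} if its order is not divisible by $r$. A connected invariant then carries $\epsilon$ to the power
\begin{equation} \label{power}
2g-2+2l''+\#\{\text{twisted markings and twisted relative points}\}.
\end{equation}
The last term cannot equal $1$. So \eqref{power} is nonnegative as soon as there is an insertion, and by dimension $\sH(\cO)/\sH(1)\in\Lambda'[y,\epsilon,z]$. Let $\sH_0(\cO)$ be its value at $\epsilon=z=0$.

Write $\Gamma'$ for the factor of $\Gamma$ involving the $p_k$ with $r\nmid k$. For $\zeta\in\bZ_r$, direct substitution gives
\begin{equation} \label{limit}
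e^{-p_r/r\epsilon}\ \Gamma(\zeta e^{\epsilon x};w)\ e^{p_r/r\epsilon}=\big(e^{x\xi(w)}+O(\epsilon)\big)\,\Gamma'(\zeta e^{\epsilon x};w),
\end{equation}
where the first factor involves only powers of $w^r$. Note that $\Gamma'(\zeta;w)=\Gamma(\zeta;w)$, and that $\Gamma'(e^{\epsilon x};w)=1+\epsilon xJ(w)+O(\epsilon^2)$.

\begin{proposition} \label{1D}
We have $\sH_0(\so_{N_1}\cdots\so_{N_s})=R(p_{N_1}\cdots p_{N_s})$. Moreover, $\sH_0$ is a linear isomorphism from $\bC[\tau_j(\one_k),\tau_j([0])]$ to $\Lambda'[y]$.
\end{proposition}

\begin{proof}
By \eqref{power}, three kinds of connected series survive at $\epsilon=0$, all of genus zero. They have one point descendent, one twisted descendent, or two twisted descendents. We denote them by $\langle\!\langle\cdot\rangle\!\rangle$.

The maps of the first kind lift to the cyclic cover $\bP^1$ of $\bP^1[r]$. By dimension and the evaluation $\langle\tau_{j-1}([0])\,|\,(j)\rangle_0=1/j!$ on $\bP^1$, at $z=0$ the series $\langle\!\langle\tau_{j-1}([0])\rangle\!\rangle$ is $y_j/j!$ plus a polynomial in $y_1,\dots,y_{j-1}$. The second assertion thus follows from the first. By Lemma \ref{R}, $R(\prod p_{N_i})=\prod[w^0](\xi^{N_i/r}J)\cdot1$. By Wick's theorem, it suffices to show that at $z=0$
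\begin{equation} \label{12pt}
\langle\!\langle\so_N\rangle\!\rangle=\sum_{n>0}p_n\,[w^{-n}]\xi^{N/r},\qquad
\langle\!\langle\so_N\so_{N'}\rangle\!\rangle=\sum_{n>0}n\,[w^n]\xi^{N/r}\cdot[w^{-n}]\xi^{N'/r}.
\end{equation}

We use localization as in \cite[Section 2]{JPT}. Let $\sB(\cO)$ be the contribution to $\sH(\cO)$ of maps to the unexpanded target. Rubber with $b$ simple branch points contributes $(-\epsilon F_2/z)^b/b!$, so
\begin{equation} \label{HB}
\sH(\cO)=e^{-\epsilon F_2/z}\,\sB(\cO).
\end{equation}
Put $\mathsf e_k(x)=r\sum_jx^j\tau_j(\one_k)$. Let $m=r(M+1)-k$ with $M\geq0$, and $x=m/z$. An edge of degree $m$ is attached to its vertex in the sector $k$, with weight
$$
\frac1m\cdot\frac{x^M}{M!}\cdot\frac{r}{z/m-\psi}.
$$
So applying $\frac{M!}{x^{M+1}}\alpha_m$ to $\sB$ amounts to inserting $\mathsf e_k(x)$, where contracted connected components are now allowed. With one such insertion there are no contracted components, by monodromy. With two, they only add a constant to the connected series.

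By \eqref{HB}, \eqref{conj} and \eqref{limit}, this operator acts on $\sH/\sH(1)$ at $\epsilon=0$ as $[w^0](AJ)=\sum_nA_n\alpha_n$, where
$$
A=\sum_nA_nw^n=\frac{M!}{x^{M+1}}w^me^{x\xi}=\sum_{j\in\bZ}\frac{x^j}{(M+1)_{j+1}}\,w^{-k-rj}\,(w^r\xi)^{M+1+j}.
$$
Here $(c)_{j+1}$ is extended to negative $j$ as a ratio of Gamma functions. Therefore
\begin{equation} \label{AA}
\langle\!\langle\mathsf e_k(x)\rangle\!\rangle=\sum_{n>0}A_{-n}p_n,\qquad
\langle\!\langle\mathsf e_k(x)\mathsf e_{k'}(x')\rangle\!\rangle\equiv S:=\sum_{n>0}nA_nA'_{-n},
\end{equation}
where $\equiv$ ignores terms independent of $y$.

We now remove the condition that $M=(xz+k)/r-1$ be an integer. Fix a monomial in $p$ and $y$. By localization, its coefficient on either left side is rational in $x,x',z$. The denominator is a product of factors $1+xz/d$ and $1+x'z/d$; it has no factor $z$, because the invariants are polynomial in $z$. The coefficient in $A_n$ is also rational, and regular at $z=0$, with
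$$
A|_{z=0}=\sum_{j\in\bZ}\frac{x^j}{(k/r)_{j+1}}\,\xi^{j+k/r}.
$$
By Zariski density, the first formula in \eqref{12pt} follows.

For the second we write $S$ as a finite sum. Let $z+w\xi'(w)=\sum_ic_iw^i$. Then $nA_n=x\sum_ic_iA_{n-i}$, and likewise for $A'$. Hence
\begin{align*}
\Big(\frac1x+\frac1{x'}\Big)S&=\sum_ic_i\sum_{n>0}\big(A_{n-i}A'_{-n}-A_nA'_{-n-i}\big)\\
&=\sum_{i>0}c_i\sum_{0<n\leq i}A_{n-i}A'_{-n}-\sum_{i<0}c_i\sum_{i<n\leq0}A_{n-i}A'_{-n}.
\end{align*}
For each monomial in $y$, the last line is a finite sum, and so is rational and regular at $z=0$. By density it computes the left side of \eqref{AA} there. The series $A|_{z=0}$ and $A'|_{z=0}$ satisfy the same recursion with $z=0$. For them, the sum $S$ and the telescoping converge in $\bC(x)((x'))$. Thus \eqref{AA} holds at $z=0$. Take the coefficient of $x^jx'^{j'}$ with $j,j'\geq0$. This gives \eqref{12pt}, since neither side has a term independent of $y$.
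\end{proof}

\subsection{Local insertions and boundary conditions}

Let $\cY=[(\bC^2\times\bP^1)/\bZ_r]\supset\cU$, relative to the fiber $[\bC^2/\bZ_r]$ at $\infty$. A boundary condition is a partition $\mu$, the ramification profile over the coarse curve $\bP^1/\bZ_r$. Each part determines its sector, which is trivial exactly when the part is divisible by $r$. We weight each part by the unit of its sector. For $\cO\in\cG$, let
$$
Y(\cO|\mu)=\sum_g(-v^2)^{g-1}\langle\cO\,|\,\mu\rangle'_g,\qquad
\Phi(\cO)=\frac{\sum_\mu Y(\cO|\mu)p_\mu}{\sum_\mu Y(1|\mu)p_\mu}.
$$
Give $p_m$ the degree $m/r$ if $r\nmid m$, and $m/r+1$ if $r\mid m$.

\begin{proposition} \label{Phi}
$\Phi:\cG\to\bK[\mathbf t][p_1,p_2,\dots]$ is an isomorphism of graded $\bK[\mathbf t]$-modules.
\end{proposition}

\begin{proof}
The denominator cancels the connected components without insertions. Every other component is constrained to pass through $o$, and so lies in the zero section. Its invariant is therefore a polynomial in $\mathbf t$. The dimension formula shows that $\Phi$ preserves degrees. By the graded Nakayama lemma, it suffices to prove bijectivity at $\mathbf t=0$.

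First set $t_1=-t_2=t$. The zero section is the $r$-th root stack of $\bP^1[r]$ at $\infty$, and the two have the same relative theory \cite{AF}. The normal bundle is $L_0\oplus L_0^{-1}$ with $L_0$ torsion. By Mumford's relation \cite{BGP}, the inverse Euler class of its index is $t^{\rho_1}(-t)^{\rho_2}$, where $\rho_1=-\chi(f^*L_0)$ and $\rho_2=-\chi(f^*L_0^{-1})$. Also, $\pt$ restricts to $-t^2[0]$. By Riemann--Roch, $\rho_1+\rho_2+2l''$ equals \eqref{power}, and $\rho_2-(g-1)$ is a sum of ages. Hence $\Phi(\cO)$ becomes $\sH(\cO)/\sH(1)$ with $\epsilon=vt$, after renaming $y_j$ as $p_{rj}$ and rescaling the variables and the descendents by elements of $\bK^*$. Now apply Proposition \ref{1D}.
\end{proof}

The \emph{one-leg part} of a vertex $V$ is $V(\emptyset,\emptyset,\cdot)$. By gluing a tube, we can convert it to any framing of the third leg, with degrees $(\delta_1,\delta_2)$. Denote the result by $V^{\delta_1,\delta_2}(\mu)$. The fiber weights at $\infty$ are $s_i=t_i-\delta_iz$.

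Degenerate the zero section of $\cY$ into two teardrops meeting at a non-stacky point. This gives
\begin{equation} \label{YT}
Y(\cO|\cdot)=V_\GW(\cO)^{\delta_1,\delta_2}\cdot\mathsf T .
\end{equation}
Here $\mathsf T$, which includes the gluing factor, is the theory of a bundle of degrees $(-\delta_1,-\delta_2)$ over a teardrop, relative to both ends. In each degree it is a square matrix, and it is invertible by Proposition \ref{Phi}. Its poles are again bounded by \eqref{base}. For any vertex $V$, define $Y(V|\cdot)=V^{\delta_1,\delta_2}\cdot\mathsf T$. By the degeneration formula, this does not depend on the framing.

\subsection{The anti-diagonal cap}

Take the framing $(\delta,-\delta)$, so that the bundle is $L\oplus L^{-1}$ with $\deg L=\delta$. Set $t_1=-t_2=t$, $s=t-\delta z$ and $\epsilon=vt$. By \eqref{base}, tubes have no pole along $t_1+t_2=0$. For a vertex with polynomial entries, we may therefore define
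$$
\mathsf C(V)=\sum_\mu V^{\delta,-\delta}(\mu)\big|_{t_1=-t_2=t}\ s^{\ell(\mu)}p_\mu .
$$
Let $\Sigma$ be the rescaling $p_m\mapsto v^{m/r}e^{\pi im\delta}p_m$. Let $\cO\mapsto\cO^\flat$ be the substitution
$$
\tau_j(\one_k)\mapsto v^{-1}e^{\pi i\{-k\delta\}}\tau_j(\one_k),\qquad\tau_j(\pt)\mapsto-v^{-2}\tau_j([0]).
$$

\begin{lemma} \label{GW-cap}
For $\cO\in\cG$, we have $\mathsf C(V_\GW(\cO))=e^{v\delta F_2}\,\Sigma\,\sH(\cO^\flat)$.
\end{lemma}

\begin{proof}
We compute the inverse Euler class of the index of $L\oplus L^{-1}$ on a fixed locus of degree $n$, with $b$ simple branch points in the rubber. On an edge of degree $m$, the weights of $H^0(L)$ are $s+iz/m$ for $0\leq i\leq m\delta$. The weights of $H^1(L^{-1})$ are the negatives of those with $0<i<m\delta$. Over $0$ and $\infty$, Mumford's relation applies. The result is
$$
(-1)^\rho\,t^{2g-2+\ell(\mu)+l'-b}\,s^{b-\ell(\mu)},\qquad\rho=-\chi(f^*L^{-1})=g-1+n\delta+\sum\{-k\delta\}.
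$$
The normalizing factor of $Z_\GW$ is $(-1)^{g-1}v^{2g-2+\ell(\mu)+n/r}$. Hence $\mathsf C(V_\GW(\cO))=\Sigma\,e^{-vsF_2/z}\,\sB(\cO^\flat)$. Now use \eqref{HB} and $t-s=\delta z$.
\end{proof}

\section{Reconstruction from one leg}

\subsection{One leg}

\begin{lemma} \label{one-leg}
Let $V$ be an admissible vertex whose one-leg part vanishes for $|\mu|<n$. Then $Y(V|\mu)\in\bK[\mathbf t]$ for $|\mu|=n$.
\end{lemma}

\begin{proof}
We show that there is no pole along a given $\kappa$. Call $\kappa$ \emph{special} if it is proportional to $t_i-\theta z$ for some $i\in\{1,2\}$ and $\theta\in\bQ$. By symmetry we may take $i=1$. In that case, choose a framing with $\delta_1>0$ if $\theta\leq0$, and with $\delta_1<0$ if $\theta>0$. Otherwise choose any framing. Neither $s_1$ nor $s_2$ is proportional to $\kappa$. The same is true of the weights of the space \eqref{base} for $\mathsf T$, since these occur only for $\delta_i<0$, and are then proportional to $t_i-\theta'z$ with $\delta_i\leq\theta'\leq0$. So $\mathsf T$ has no pole along $\kappa$, and it suffices to treat $V^{\delta_1,\delta_2}(\mu)$.

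Let $\cW$ be a test space containing the cone of the framing $n_3=(-\delta_1,-\delta_2,-1/r)$. We claim that $nC_3$ is the only cycle in its $\kappa$-equivalence class that contributes. If $\kappa$ is not special, $C_3$ occurs in no $\dv(\kappa|_D)$, so there is no other effective cycle. If $\kappa$ is special, the effective cycles have the form $nC_3+k\dv(\kappa|_{D_2})$. The values of $t_1-\theta z$ on $e_1,e_3,n_3$ are
$$
1,\qquad-r\theta,\qquad\theta-\delta_1 .
$$
Up to a common sign, which we normalize to be $+$, they give the signs of the coefficients of $C_3$, of $C_1$, and of a third edge. If $\theta\neq0$, the last two signs are opposite, so $k=0$. If $\theta=0$, then $k\leq0$. For $k<0$ the cycle involves only the one-leg part of $V$ in degree less than $n$, which vanishes. This proves the claim.

Thus $Z_\GW(\cW;V,\Xi)_{nC_3}$ has no pole along $\kappa$. Take $\Xi$ to be a polynomial in the point descendents at the smooth end of $C_3$. By degeneration, this series is the gluing of $V^{\delta_1,\delta_2}$ to the theory of $\bC^2\times\bP^1$ with insertion $\Xi$. By Proposition \ref{Phi} for $r=1$, we can choose $\Xi$ with $\Phi(\Xi)=p_\mu$. The series is then $(s_1s_2)^{\ell(\mu)}V^{\delta_1,\delta_2}(\mu)$ times an element of $\bK^*$.
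\end{proof}

\subsection{Three legs}

The $x_1$-axis is a limit of the curves $\{x_2=0,\ x_3=cx_1^b\}$, which are finite over the $x_3$-axis. This is the reason for the following lemma.

\begin{lemma} \label{three-leg}
An admissible vertex whose one-leg part vanishes is zero.
\end{lemma}

\begin{proof}
Suppose not. Among the nonzero entries, choose sizes $d_i=|\mu^i|$ with $d_1+d_2$ minimal. Exchanging $x_1$ and $x_2$ if necessary, we may assume $d_1>0$. Put $\bd=\sum d_iC_i$.

For $b>0$ with $ab\equiv1\bmod r$, let $\kappa$ be the primitive positive multiple of $t_3-bt_1$. Give the first leg the framing $n_1=\frac1r(-1,1,-b)$, and keep the standard $n_2$ and $n_3$. The function $\max(0,-ct_1,-t_2,-t_3)$, with $c>b$, is strictly convex on the four cones. So they extend to a projective fan. Resolving the singularities other than $o$ gives a test space $\cW$.

Among $e_1,e_2,e_3$, the character $\kappa$ vanishes only on $e_2$. So the effective cycles equivalent to $\bd$ have the form $\bd+k\dv(\kappa|_{D_2})$. Since $\kappa(n_3)<0$, we have $k\leq0$. Since $\kappa(e_3)>0$, a cycle with $k<0$ has smaller $d_1$ and the same $d_2$, and does not contribute. Hence $Z_\GW(\cW;V,\Xi)_\bd$ has no pole along $\kappa$.

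Invert the matrices $E\Psi$ on the three legs, as in the proof of Proposition \ref{capped}, to write $V$ in terms of a bare vertex $V^\circ$. Then
\begin{equation} \label{bare}
Z_\GW(\cW;V,\Xi)_\bd=\sum_{|\mu^i|=d_i}V^\circ(\mu^1,\mu^2,\mu^3)\prod_{i=1}^3G_i(\mu^i),
\end{equation}
where $G_i$ is the ordinary localization contribution of the edge $C_i$ and its smooth end. At that end, insert $\tau_{k_1}\cdots\tau_{k_m}$ of the toric divisor of $n_i$, with all $k_j\geq m$.

The lowest power of $v$ in $G_i(\mu)$ comes from graphs in which each part of $\mu$ ends on its own genus zero vertex. By the dimension of $\overline M_{0,m'+1}$, no such vertex can carry $m'\geq2$ of these markings. Up to a nonzero monomial in $t_i$ and $v$ which does not depend on $\mu$, we find
$$
G_i(\mu)=v^{-\ell(\mu)}\big(E_i(\mu)f(\mu)+O(v)\big),\qquad f(\mu)=\sum_\iota\prod_{j=1}^m\mu_{\iota(j)}^{1-k_j}.
$$
Here $\iota$ runs over injections from the markings to the parts, and $E_i(\mu)\neq0$ is the leading weight with no insertion. The functions $f$ span all functions on partitions of $d_i$. Indeed, given a linear form that kills them, take $m$ to be the largest length in its support, and use the linear independence of exponentials in $k_1,\dots,k_m$.

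Consider the entries $v^{-\sum\ell(\mu^i)}V^\circ(\mu^1,\mu^2,\mu^3)$ of sizes $d_i$. Let $V_0$ be their coefficients at the lowest power of $v$ that occurs in any of them. These are rational functions, not all zero, and independent of $b$. By \eqref{bare} and the spanning property, each entry of $V_0E_1E_2E_3$ has no pole along $\kappa$.

The functions $E_2$ and $E_3$ do not depend on $b$, so for large $b$ they have no zero along $\kappa$. The normal line bundle of $C_1$ in the direction $x_3$ has degree $b/r>0$, and weight $t_3-bt_1$ at the smooth end. On each edge it has exactly one section of that weight, and no other weight in $E_1$ is proportional to $\kappa$. So $E_1(\mu^1)$ has a pole of order $\ell(\mu^1)>0$. Therefore $V_0$ vanishes along $t_3=bt_1$ for infinitely many $b$, which is a contradiction.
\end{proof}

\begin{theorem} \label{structure}
Every homogeneous admissible vertex is $V_\GW(\cO)$ for a unique $\cO\in\cG$, which is homogeneous of the same degree.
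\end{theorem}

\begin{proof}
Uniqueness follows from Proposition \ref{Phi}. Let $V$ have degree $e$, and let $n$ be the least size for which its one-leg part is nonzero. By Lemma \ref{one-leg} and the invertibility of $\mathsf T$, the sum $P=\sum_{|\mu|=n}Y(V|\mu)p_\mu$ is a nonzero polynomial of degree $e$. In particular $n\leq re$. The vertex $V-V_\GW(\Phi^{-1}P)$ is admissible of degree $e$, and its one-leg part vanishes in sizes at most $n$. After finitely many such steps the one-leg part vanishes, and Lemma \ref{three-leg} applies.
\end{proof}

\section{GW/PT correspondence}

\subsection{The anti-diagonal cap for stable pairs}

Let $\cA$ be as in \eqref{PT-local}. Define operators on $\Lambda$ by
$$
\sum_jx^j\,\widehat\sch_j(\zeta)=[w^0]\,\Gamma(\zeta e^{-xt};w).
$$

\begin{lemma} \label{PT-cap}
$\displaystyle\mathsf C(V_\PT(\cA))=\sigma(\lambda)\,Q^{-\delta F_2}\prod_i\widehat\sch_{j_i}(\zeta_i)\ \exp\Big(\frac{(-1)^ap_r}{rt}\Big)s_\lambda$.
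\end{lemma}

\begin{proof}
The PT rubber matrix is the identity modulo $s_1+s_2=t_1+t_2$ \cite{OP2, MPT, PP1}. The fixed points at $o$ are isolated. They are given by a partition $\nu$ with a reverse plane partition $\pi$ on it \cite{PT2}. We claim that only $\pi=0$ contributes.

Restrict to the subtorus on which $x_1,x_2,x_3$ have characters $X,X^{-1},Z$. Let
$$
G=\sum_\square X^{c(\square)}Z^{-\pi(\square)}=\sum_kG_k(X)Z^{-k},\qquad H=G+\overline G-(1-X)(1-X^{-1})G\overline G .
$$
The vertex character of $\bC^3$ is $(H(X,Z)-H(X,1))/(1-Z)$. The coefficient of $X^0$ in $H$ is invariant under $Z\mapsto Z^{-1}$. It vanishes at $Z=1$, since $H(X,1)=\sum_\square(X^h+X^{-h})$. So the constant term of the vertex character is half that of $H$. The terms with $k=0$ cancel, because the boxes with $\pi=0$ form a partition. What remains is
$$
-\frac12\sum_{k>0}\|(1-X)G_k\|^2,
$$
where $\|\cdot\|^2$ is the sum of the squares of the coefficients. This is negative if $\pi\neq0$. The subtorus contains $\bZ_r$, so the $\bZ_r$-invariant part has the same constant term. The localization weight therefore vanishes at $t_1+t_2=0$, as claimed.

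The remaining pairs are $F_\nu=\bigoplus_{\square\in\nu}L^{-c(\square)}$, where $\nu$ has core $\lambda$. They satisfy
$$
\chi(F_\nu)=\sum_\square\big(1+\lfloor-c\delta\rfloor\big),\qquad\ch_3(F_\nu)=-\delta\,c(\nu).
$$
The virtual tangent space is $\sum_\square R\Gamma(L^h\oplus L^{-h})$. As in Lemma \ref{GW-cap}, its Euler class is
$$
\prod_\square(-1)^{\lfloor h\delta\rfloor}hs\cdot\prod_{r\mid h}(-ht).
$$
By \cite{Vas}, the Nakajima class $\mu$ restricts at $\nu$ to $s^{|\nu|-\ell(\mu)}\,\chi^\nu(\mu)\prod_\square h\,/\,\mathfrak z(\mu)$, where $\chi^\nu$ is the character of the symmetric group. By \eqref{zero-mode}, $\sch_j(\zeta)$ restricts to the eigenvalue of $\widehat\sch_j(\zeta)$ on $s_\nu$. So $F_\nu$ contributes the result of applying $Q^{-\delta F_2}\prod\widehat\sch_{j_i}(\zeta_i)$ to $\sigma(\nu)s_\nu/\prod_{r\mid h}(-ht)$. Now use Lemma \ref{sign}.
\end{proof}

\subsection{The local correspondence}

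We do not know in advance that $V_\PT$ is rational, so we cannot substitute $Q=e^{-v}$ in it. Instead, choose a basis $\{f_i\}$ of $\bL$ over $\bL_0$ with $f_0=1$.

Fix $\cA$ and $k_1,\dots,k_l$. For $A\subset\{1,\dots,l\}$, write $\tau_A(\gamma)=\prod_{j\in A}\tau_{k_j}(\gamma)$. Let $\be=\pt/(rt_1t_2t_3)$ be the idempotent at $o$. Expand
$$
V_\PT\big(\cA\,\tau_A(\be)\big)=\sum_if_i\,V_{A,i}.
$$
For each entry the sum is finite. The $V_{A,i}$ have entries in $\bS\otimes\bL_0$, and so are homogeneous vertices.

\begin{proposition} \label{local}
There are homogeneous elements $\cO_{B,i}\in\cG$ such that, for all $A$ and $i$,
\begin{equation} \label{contact}
V_{A,i}=\sum_{B\subset A}V_\GW\big(\cO_{B,i}\ \overline{\tau_{A\setminus B}(\be)}\big).
\end{equation}
At $\mathbf t=0$, we have $\cO_{\emptyset,0}=\Theta(\cA)$, and $\cO_{\emptyset,i}=0$ for $i\neq0$.
\end{proposition}

\begin{proof}
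We use induction on $A$. Let $V$ be $V_{A,i}$ minus the terms of \eqref{contact} with $B\neq A$. By Theorem \ref{structure}, it suffices to show that $V$ is admissible.

By Theorem \ref{known} 3), the test insertions of Definition \ref{adm} are spanned over $\bK[\mathbf t]$ by their images $\overline\Xi$ under the bar operation. Here we use that the K\"unneth components of a diagonal class vanishing at $o$ may be taken to vanish at $o$. On a test space $\cW$, take the coefficient of $f_i$ in $Z_\PT(\cW;\cA\,\tau_A(1)\,\Xi)_\bd$, and subtract
$$
\sum_{B\subsetneq A}Z_\GW\big(\cW;\ \cO_{B,i}\ \overline{\tau_{A\setminus B}(1)\,\Xi}\big)_\bd .
$$
By Lemma \ref{regular}, the sum of this difference over a $\kappa$-equivalence class has no pole along $\kappa$. Now write $1=\be+(1-\be)$, and apply Proposition \ref{capped} and Theorem \ref{known}. The bar operation is multiplicative on insertions supported at different fixed points. So the terms in which a proper subset of $A$ is placed at $o$ cancel by induction. What is left is $Z_\GW(\cW;V,\overline\Xi)_\bd$. Hence $V$ is admissible.

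For the last assertion take $A=\emptyset$. The series of Lemma \ref{PT-cap} is rational in a root of $Q$. So it equals $\mathsf C(V_{\emptyset,0})$, and $\mathsf C(V_{\emptyset,i})=0$ for $i\neq0$. By Lemma \ref{GW-cap}, $\sH(\cO^\flat_{\emptyset,i})=0$ for $i\neq0$, and
$$
\sH(\cO^\flat_{\emptyset,0})=\sigma(\lambda)\prod_i\widehat\sch_{j_i}(\zeta_i)\ e^{p_r/r\epsilon}\ \Sigma^{-1}s_\lambda .
$$
Divide by $e^{p_r/r\epsilon}$ and set $\epsilon=z=0$. By \eqref{limit} and Lemma \ref{R}, the operator $\widehat\sch_j(\zeta)$ becomes
$$
[w^0]\Big(\frac{(-\xi/v)^j}{j!}\,\Gamma(\zeta;w)\Big)=R\ \frac{(-1/v)^j}{j!}\,[w^{rj}]\,\Gamma(\zeta;w)\ R^{-1}.
$$
Since $R$ fixes $s_\lambda$, we obtain $\sH_0(\cO^\flat_{\emptyset,0}|_{\mathbf t=0})=R\,\Sigma^{-1}\Theta(\cA)$. By Proposition \ref{1D}, $\sH_0$ is injective, so $\cO_{\emptyset,i}|_{\mathbf t=0}=0$ for $i\neq0$. The same proposition shows that $\cO^\flat_{\emptyset,0}|_{\mathbf t=0}$ is $\Theta(\cA)$ evaluated at $p_N=v^{-N/r}e^{-\pi iN\delta}\so_N$. Undoing $\flat$ gives \eqref{subst}, because $N\delta+\{-N\delta\}=\lceil N\delta\rceil$.
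\end{proof}

\subsection{Proof of Theorem \ref{main}}

Choose homogeneous equivariant lifts of the $\gamma_j$. Expand each lift in the idempotents of the fixed points, and apply Proposition \ref{capped}. Expanding the vertex at each stacky point $o$ in the basis $\{f_i\}$, we write the equivariant PT series as a finite sum
$$
\sum_{\mathbf i=(i_o)}\Big(\prod_of_{i_o}\Big)Z_{\mathbf i},\qquad Z_{\mathbf i}\in\bS\otimes\bL_0 .
$$
By Theorem \ref{known} and \eqref{contact}, after the substitution $Q=e^{-v}$,
$$
Z_{\mathbf i}=\sum_{(B_o)}\Big(\prod_o\prod_{j\in B_o}\gamma_j|_o\Big)\ Z_\GW\Big(\cX;\ \prod_o\cO^o_{B_o,i_o}\cdot\overline{\prod_{j\notin\bigcup B_o}\tau_{k_j}(\gamma_j)}\Big)_\beta ,
$$
where the $B_o$ run over disjoint subsets of $\{1,\dots,l\}$. Since $\cX$ is projective, every GW series on the right lies in $\bK[\mathbf t]$. Hence $Z_{\mathbf i}\in\bL_0[\mathbf t]$, and we may set $\mathbf t=0$.

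The $\gamma_j$ have positive degree, so $\gamma_j|_o$ vanishes at $\mathbf t=0$. Only the term with all $B_o$ empty survives. By Proposition \ref{local}, it vanishes unless all $i_o=0$. The non-equivariant PT series is therefore $Z_{\mathbf 0}|_{\mathbf t=0}$. This lies in $\bL_0$, and equals $Z_\GW(\cX;\overline\Xi\prod_o\Theta(\cA_o))_\beta$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part 1) is a special case, and 3) follows from Lemma \ref{iso}. For 2), expand each $s_{\lambda_o}$ in the $p_{\mu_o}$. By \eqref{subst}, the resulting powers of $v$ are congruent modulo $2$ to the virtual dimension plus $\sum_o\ell(\mu_o)$. Transposing $\lambda$ multiplies $\chi^\lambda(\mu)$ by $(-1)^{|\lambda|-\ell(\mu)}$. Up to an overall sign, this is the effect of $v\mapsto-v$.
\end{proof}

\subsection{An example}

Let $\cX=\bP(1,1,1,2)$, and let $\beta$ be the class of the rulings through the vertex, so that $d_\beta=5/2$. Impose incidence to a line in the $\bP^2$ at infinity. Take $\cA=[(1)]\,\sch_1(-1)$. Then
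$$
\Theta(\cA)=\tfrac23p_1^3+\tfrac43p_3=2v^{-1/2}\,\tau_1(\one_1)-\tfrac23v^{3/2}\,\tau_0(\one_1)^3 .
$$
On the PT side only $\chi=1,2$ contribute, and the series is
$$
-2\big(Q^{1/2}+Q^{-1/2}\big)=-4-\tfrac12v^2+\cdots.
$$
On the GW side, localization gives $\langle\tau_1(\one_1)\rangle_0=2$, $\langle\tau_1(\one_1)\rangle_1=-\frac16$ and $\langle\tau_0(\one_1)^3\rangle_0=-\frac14$. The series is $-4-(\frac13+\frac16)v^2+\cdots$, in agreement with Theorem \ref{main}.

\subsection{The non-toric case}

The statement of Theorem \ref{main} does not involve the torus, and $\Theta$ depends only on the singularity. This suggests the following, which we do not prove. It contains the descendent conjecture of \cite{PP3} for classes of positive degree.

\begin{conjecture}
Theorem \ref{main} holds for every projective 3-fold with terminal quotient singularities.
\end{conjecture}

\begin{thebibliography}{99}

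\bibitem{AF} D. Abramovich and B. Fantechi, \emph{Orbifold techniques in degeneration formulas}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 16 (2016).

\bibitem{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem{BM} A. Brini and J. Ma, \emph{Integral and higher-genus quantum McKay correspondence in type D}, arXiv:2610.22359.

\bibitem{BCY} J. Bryan, C. Cadman and B. Young, \emph{The orbifold topological vertex}, Adv. Math. 229 (2012).

\bibitem{BGP} J. Bryan, T. Graber and R. Pandharipande, \emph{The orbifold quantum cohomology of $\bC^2/\bZ_3$ and Hurwitz--Hodge integrals}, J. Algebraic Geom. 17 (2008).

\bibitem{BP} J. Bryan and R. Pandharipande, \emph{The local Gromov--Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).

\bibitem{FK} I. Frenkel and V. Kac, \emph{Basic representations of affine Lie algebras and dual resonance models}, Invent. Math. 62 (1980).

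\bibitem{Joh} P. Johnson, \emph{Equivariant GW theory of stacky curves}, Comm. Math. Phys. 327 (2014).

\bibitem{JPT} P. Johnson, R. Pandharipande and H.-H. Tseng, \emph{Abelian Hurwitz--Hodge integrals}, Michigan Math. J. 60 (2011).

\bibitem{KKLW} V. Kac, D. Kazhdan, J. Lepowsky and R. Wilson, \emph{Realization of the basic representations of the Euclidean Lie algebras}, Adv. Math. 42 (1981).

\bibitem{LL} B. Leclerc and S. Leidwanger, \emph{Schur functions and affine Lie algebras}, J. Algebra 210 (1998).

\bibitem{Lin1} Y. Lin, \emph{Moduli spaces of semistable pairs on projective Deligne--Mumford stacks}, arXiv:2006.16530.

\bibitem{Lin2} Y. Lin, \emph{Relative orbifold Pandharipande--Thomas theory and the degeneration formula}, arXiv:2104.08780.

\bibitem{Liu} C.-C. M. Liu, \emph{Localization in Gromov--Witten theory and orbifold Gromov--Witten theory}, Handbook of Moduli, Vol. II (2013).

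\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.

\bibitem{MNOP} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory I, II}, Compos. Math. 142 (2006).

\bibitem{MOOP} D. Maulik, A. Oblomkov, A. Okounkov and R. Pandharipande, \emph{Gromov--Witten/Donaldson--Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011).

\bibitem{MPT} D. Maulik, R. Pandharipande and R. P. Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem{MR} D. Maulik and D. Ranganathan, \emph{The GW/PT conjectures for toric pairs}, arXiv:2603.07772.

\bibitem{MS} D. Morrison and G. Stevens, \emph{Terminal quotient singularities in dimensions three and four}, Proc. Amer. Math. Soc. 90 (1984).

\bibitem{OOP} A. Oblomkov, A. Okounkov and R. Pandharipande, \emph{GW/PT descendent correspondence via vertex operators}, Comm. Math. Phys. 374 (2020).

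\bibitem{OP1} A. Okounkov and R. Pandharipande, \emph{The equivariant Gromov--Witten theory of $\bP^1$}, Ann. of Math. 163 (2006).

\bibitem{OP2} A. Okounkov and R. Pandharipande, \emph{The local Donaldson--Thomas theory of curves}, Geom. Topol. 14 (2010).

\bibitem{PP1} R. Pandharipande and A. Pixton, \emph{Descendents on local curves: rationality}, Compos. Math. 149 (2013).

\bibitem{PP2} R. Pandharipande and A. Pixton, \emph{Descendent theory for stable pairs on toric 3-folds}, J. Math. Soc. Japan 65 (2013).

\bibitem{PP3} R. Pandharipande and A. Pixton, \emph{Gromov--Witten/Pairs descendent correspondence for toric 3-folds}, Geom. Topol. 18 (2014); arXiv:1203.0468.

\bibitem{PT1} R. Pandharipande and R. P. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).

\bibitem{PT2} R. Pandharipande and R. P. Thomas, \emph{The 3-fold vertex via stable pairs}, Geom. Topol. 13 (2009).

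\bibitem{Par} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem{Ross} D. Ross, \emph{On the Gromov--Witten/Donaldson--Thomas correspondence and Ruan's conjecture for Calabi--Yau 3-orbifolds}, Comm. Math. Phys. 340 (2015).

\bibitem{RZ} D. Ross and Z. Zong, \emph{Cyclic Hodge integrals and loop Schur functions}, Adv. Math. 285 (2015).

\bibitem{Vas} E. Vasserot, \emph{Sur l'anneau de cohomologie du sch\'ema de Hilbert de $\bC^2$}, C. R. Acad. Sci. Paris 332 (2001).

\bibitem{ZZ} Z. Zhou and Z. Zong, \emph{Gromov--Witten theory of $[\bC^2/\bZ_{n+1}]\times\bP^1$}, arXiv:1612.00652.

\end{thebibliography}

\end{document}
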